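\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\mY}{\mathsf{m}(Y)}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Local smoothing and Bochner--Riesz on cones]{Sharp local smoothing and Bochner--Riesz estimates on conical singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the operator $H=\Delta_g+V_0(y)r^{-2}$ on a product cone $X=C(Y)$ of dimension $n\geq3$. For every closed Riemannian manifold $Y$, we prove $L^p$ local smoothing estimates for the wave equation and $L^p$ bounds for the Bochner--Riesz means above the index
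\[
\max\Big\{n\Big|\frac12-\frac1p\Big|-\frac12,\ \frac{n-2}2\Big|\frac12-\frac1p\Big|\Big\}.
\]
Both fail below this index as soon as $Y$ has one geodesic of length $\pi$ whose endpoints are not conjugate. On all such cones, and in every dimension, this solves the two problems up to the endpoint. The critical exponent is $2(n+2)/n$, and not the Euclidean exponent $2n/(n-1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns $L^p$ estimates for the wave group and for spectral multipliers on a product cone. Let $(Y,h)$ be a closed Riemannian manifold of dimension $n-1\geq2$, and let $X=C(Y)=(0,\infty)\times Y$ carry the metric $g=dr^2+r^2h$. With $\Delta_g\geq0$ and a real function $V_0\in C^\infty(Y)$, put
\begin{equation}\label{oper}
H=\Delta_g+V_0(y)r^{-2},\qquad P=\Delta_h+V_0(y)+\frac{(n-2)^2}4.
\end{equation}
We assume throughout that $P\geq0$ on $L^2(Y)$, and we take the Friedrichs extension of $H$ from $C_c^\infty(X)$. We write
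\[
a_p=\Big|\frac12-\frac1p\Big|.
\]

On $\R^n$, the wave group loses $(n-1)a_p$ derivatives in $L^p$ at a fixed time \cite{Mi,Pe}. Sogge's local smoothing conjecture \cite{So91} says that, for $p\geq2$, integration in time reduces the loss to any number larger than
\begin{equation}\label{Euc}
\max\{na_p-\tfrac12,\ 0\}.
\end{equation}
It implies the Bochner--Riesz conjecture, which has the same index \eqref{Euc}. The critical exponent is $p=2n/(n-1)$. The case $n=2$ is a theorem of Guth, Wang and Zhang \cite{GWZ}, and proofs in higher dimensions have recently been announced; see \cite{OA} and the discussion in \cite{Wang}. On closed manifolds the fixed-time estimate is due to Seeger, Sogge and Stein \cite{SSS}. Local smoothing with loss arbitrarily close to $na_p-\frac12$ was proved there by Beltran, Hickman and Sogge \cite{BHS} for $p\geq 2(n+1)/(n-1)$. Gan, He, Li and Wu \cite{GHLW} enlarged this range, and in odd dimensions they reached the limit set by the special metrics of Minicozzi and Sogge \cite{MiS}.

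On cones, the study of the wave kernel goes back to Cheeger and Taylor \cite{CT}. Strichartz estimates hold for every $Y$, see Zhang and Zheng \cite{ZZ}. Jia and Zhang \cite{JZ1} asked how the conjugate points of $Y$ and the potential affect estimates that are not based on $L^2$. They proved pointwise dispersive estimates when the conjugate radius of $Y$ exceeds $\pi$. Taira \cite{Ta} showed that these can fail over small spheres, and \cite{JZ2} bounds the loss by the multiplicity of the conjugate points.

Much less is known about $L^p\to L^p$ estimates. M\"uller and Seeger \cite{MS} studied the regularity of waves on cones in mixed radial--angular norms, and Li and Lohou\'e \cite{LL} proved $L^p$ estimates for the wave equation on certain cones. For Bochner--Riesz means, the index \eqref{Euc} was obtained on non-trapping asymptotically conic manifolds in the Stein--Tomas range $a_p\geq1/(n+1)$ by Guillarmou, Hassell and Sikora \cite{GHS}; see also \cite{COSY}. Jia, Zhang and Zheng \cite{JZZ} settled the Bochner--Riesz problem on two-dimensional flat cones. We know of no sharp result on general cones of dimension $n\geq3$ outside the Stein--Tomas range.

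We show that \eqref{Euc} is the wrong index on most cones, and we find the right one. The reason can be seen as follows. At frequency $1$ and radius $r\sim T$, a wave of angular frequency less than $T^{1/2}$ travels radially. Its passage by the tip amounts to applying $e^{-i\pi\sqrt P}$, the diffraction coefficient of \cite{CT,FW} and the scattering matrix of \cite{MZ}. For $\R^n$ this operator is a multiple of the antipodal map. In general it is a Fourier integral operator on $Y$ which loses $(n-2)a_p$ derivatives in $L^p$. It does not depend on time, so averaging in time recovers none of this loss. This suggests the index
\begin{equation}\label{index}
\delta(p)=\max\Big\{na_p-\frac12,\ \frac{n-2}2\,a_p\Big\}.
\end{equation}
For $p\geq2$, the two expressions agree at
\[
p_n=\frac{2(n+2)}n .
\]

Let $\nu_0^2$, with $\nu_0\geq0$, be the smallest eigenvalue of $P$. As in \cite{JZ1}, set
\[
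\alpha=\nu_0-\frac{n-2}2,\qquad
q(\alpha)=\begin{cases}\infty,&\alpha\geq0,\\ -n/\alpha,&\alpha<0.\end{cases}
\]
We call $p$ \emph{admissible} if $q'(\alpha)<p<q(\alpha)$, or if $\alpha\geq0$ and $p\in\{1,\infty\}$. Note that $q(\alpha)\geq 2n/(n-2)>p_n$, and that $\alpha=0$ when $V_0=0$.

\medskip
Our first two results need no geometric assumption on $Y$.

\begin{theorem}[Local smoothing estimates]\label{thm:LS}
Let $n\geq3$, let $p\geq2$ be admissible and let $\delta>\delta(p)$. Then
\begin{equation}\label{est:LS}
\big\|e^{it\sqrt H}(1+H)^{-\delta/2}f\big\|_{L^p([0,1]\times X)}\leq C\|f\|_{L^p(X)}.
\end{equation}
\end{theorem}

\begin{theorem}[Bochner--Riesz means]\label{thm:BR}
Let $n\geq3$, let $p$ be admissible and let $\delta>\delta(p)$. Then
\begin{equation}\label{est:BR}
\sup_{\Lambda>0}\big\|(1-H/\Lambda)_+^\delta\big\|_{L^p(X)\to L^p(X)}<\infty.
\end{equation}
\end{theorem}

The \emph{multiplicity} of a geodesic segment in $Y$ is the dimension of the space of Jacobi fields along it that vanish at both ends. Let $\mY\in\{0,\dots,n-2\}$ be the smallest multiplicity of a geodesic segment of length $\pi$.

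\begin{theorem}[Necessary conditions]\label{thm:nec}
Let $2\leq p<q(\alpha)$. Suppose that \eqref{est:LS} holds, or that $\delta\geq0$ and \eqref{est:BR} holds. Then
\[
\delta\geq\max\Big\{na_p-\frac12,\ \frac{n-2-\mY}2\,a_p\Big\}.
\]
\end{theorem}

\begin{corollary}\label{cor:sharp}
Suppose that some geodesic of length $\pi$ in $Y$ has non-conjugate endpoints, and let $2\leq p<q(\alpha)$. Then each of \eqref{est:LS} and \eqref{est:BR} holds for $\delta>\delta(p)$ and fails for $0\leq\delta<\delta(p)$.
\end{corollary}

\begin{remark}
The corollary applies to every cone in the main theorem of \cite{JZ1}, since there the conjugate radius exceeds $\pi$. For an arbitrary $(Y,h)$, it applies to $(Y,c^2h)$ for all $c$ outside a discrete subset of $(0,\infty)$, because conjugate times along one geodesic are isolated.
\end{remark}

\begin{remark}
By Theorem \ref{thm:nec}, the Euclidean index \eqref{Euc} can be valid for $p$ near $2$ only if every geodesic of $Y$ refocuses at time $\pi$ with the full multiplicity $n-2$. Conjugate points thus play the opposite role to the one they have for dispersive estimates: here it is their absence that forces a loss. When $\mY>0$ and $2<p<p_n$, we do not claim that $\delta(p)$ is optimal. We also leave open the endpoint $\delta=\delta(p)$.
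\end{remark}

The proof also shows that, at a fixed time, neither the tip nor the conjugate points increase the Euclidean loss.

\begin{theorem}[Fixed-time estimates]\label{thm:fixed}
Let $n\geq3$, let $p$ be admissible and let $\delta>(n-1)a_p$. Then
\[
\sup_{t\in\R}\big\|e^{it\sqrt H}(1+t^2H)^{-\delta/2}\big\|_{L^p(X)\to L^p(X)}<\infty.
\]
\end{theorem}

We describe the main point of the proof. A wave of frequency $1$ and angular frequency $b$, observed at radius $R$, moves within an angle $\theta=b/R$ of the radial direction. Passing the tip distorts its wave packets by a factor $\theta^{-1}$ in $n-2$ directions. We show that this raises the mean square density of the packets by at most $\theta^{-(n-2)}$, whatever the caustics of $Y$ are. On the other hand, local smoothing improves in a sector of aperture $\theta$. At $p=p_n$ the two effects cancel for every $\theta$.

The notion of wave packet density is due to \cite{GHLW}, and it builds on the wave envelopes of \cite{GWZ}. Theorems \ref{thm:LS} and \ref{thm:BR} rely on the main theorems of these two papers, which are stated in Section \ref{sec:narrow}. Theorems \ref{thm:nec} and \ref{thm:fixed} do not use them.

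The paper is organized as follows. Section \ref{sec:prop} represents the half-wave propagator, and Section \ref{sec:para} records two parametrices. Section \ref{sec:narrow} proves the local smoothing estimate in a narrow sector, and Section \ref{sec:loc} proves the density bound. The two are combined in Section \ref{sec:main}. Theorems \ref{thm:LS}, \ref{thm:BR} and \ref{thm:fixed} are deduced in Section \ref{sec:thms}, and Theorem \ref{thm:nec} is proved in Section \ref{sec:nec}. Throughout, $d=n-1$, and estimates are proved for $f\in L^2\cap L^p$.

\section{The construction of the half-wave propagator}\label{sec:prop}

Let $e_k$ be an orthonormal basis of $L^2(Y)$ with $Pe_k=\nu_k^2e_k$ and $\nu_k\geq0$. The number of $\nu_k\leq\nu$ and the norms $\|e_k\|_\infty$ for these $k$ grow at most polynomially in $\nu$. We often pass from $u$ to
\[
v=r^{d/2}u\in L^2(dr\,dy),
\]
keeping the same names for operators. If $u$ is supported in $r\sim R$, then
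\begin{equation}\label{weights}
\|u\|_{L^p(X)}\sim R^{-da_p}\|v\|_{L^p(dr\,dy)},\qquad p\geq2.
\end{equation}
By Cheeger's functional calculus (\cite{CT}, \cite[Chapter 8]{Tay}), $F(\sqrt H)$ acts on the $e_k$-component of $v$ with the kernel
\begin{equation}\label{kernel}
\int_0^\infty F(\rho)\,j_{\nu_k}(\rho r)\,j_{\nu_k}(\rho r')\,d\rho,\qquad j_\nu(x)=x^{1/2}J_\nu(x).
\end{equation}
The Hankel transform, with kernel $j_\nu(\rho r)$, is unitary on $L^2(0,\infty)$. By dilation, the $L^p(X)$ operator norm of $F(c\sqrt H)$ does not depend on $c>0$.

Fix $\chi_0\in C_c^\infty((-\frac{3\pi}4,\frac{3\pi}4))$, real and equal to $1$ on $[-\frac{2\pi}3,\frac{2\pi}3]$.

\begin{lemma}\label{lem:bessel}
Let $\nu\geq0$ and $x>0$. The following bounds are uniform in $\nu$.
\begin{enumerate}
\item[(i)] $|J_\nu(x)|\leq\min\{1,(x/2)^\nu/\Gamma(\nu+1)\}$.
\item[(ii)] If $\nu\geq1$, then $\int_0^Rj_\nu(x)^2dx\lesssim R$.
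\item[(iii)] If $x\geq(1+\nu)^2$, then $j_\nu(x)=(2\pi)^{-1/2}\sum_\pm e^{\pm i(x-\frac{\pi\nu}2-\frac\pi4)}c_\pm(\nu,x)$, where $|(x\partial_x)^kc_\pm|\lesssim_k1$ and
\[
c_\pm(\nu,x)=\sum_{k<N}Q_k(\nu^2)(\pm i/x)^k+O_N\big((1+\nu)^{2N}x^{-N}\big).
\]
Here $Q_k$ is a polynomial of degree $k$, and $Q_0=1$.
\item[(iv)] If $x+\nu\geq1$, then
\[
J_\nu(x)=\frac1{2\pi}\int e^{i(x\sin\sigma-\nu\sigma)}\chi_0(\sigma)\,d\sigma+O_N\big((x+\nu)^{-N}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is classical. Part (ii) follows by integrating the bound $|J_\nu(x)|\lesssim|x^2-\nu^2|^{-1/4}$, see \cite[Sections 8.5 and 13.74]{Wat}. For (iii), use Hankel's integral \cite[Section 7.2]{Wat}
\[
c_\pm(\nu,x)=\frac1{\Gamma(\nu+\frac12)}\int_0^\infty e^{-u}u^{\nu-\frac12}\Big(1\pm\frac{iu}{2x}\Big)^{\nu-\frac12}du.
\]
Differentiate or Taylor expand the last factor. The bounds follow from $|1\pm iu/2x|^\nu\leq e^{\nu u/2x}$ and $(1-\nu/2x)^{-\nu}\lesssim1$.

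For (iv), Schl\"afli's formula gives $2\pi J_\nu(x)$ as the integral of $e^{i(x\sin\sigma-\nu\sigma)}$ along the broken line through $-\pi-i\infty$, $-\pi$, $\pi$, $\pi-i\infty$. Outside $[-\frac{2\pi}3,\frac{2\pi}3]$, $\cos\sigma$ is real and at most $-\frac12$ on this line. So the first derivative of the phase has modulus $x|\cos\sigma|+\nu$ and dominates all higher derivatives. Integrate by parts $N$ times. The corners contribute nothing, since the integrand is holomorphic near them.
\end{proof}

\begin{lemma}\label{lem:mult}
Let $p\geq2$ be admissible and let $F$ be an even Schwartz function. Put $[F]=\sup_\rho(1+|\rho|)^n|F(\rho)|$.
\begin{enumerate}
\item[(i)] $\|F(\sqrt H)\|_{L^2(X)\to L^p(X)}\lesssim[F]$.
\item[(ii)] Let $\supp\widehat F\subset[-L,L]$, $L\geq1$. Then $\one_AF(\sqrt H)\one_B=0$ if $\operatorname{dist}(A,B)>L$ and one of $A,B$ lies in $\{r>L\}$. Moreover $\|F(\sqrt H)\|_{L^p\to L^p}\lesssim L^{n/2}[F]$.
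\item[(iii)] $\|F(\sqrt H)\|_{L^p\to L^p}$ is bounded by a Schwartz seminorm of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=\one_{[0,1]}(\sqrt H)f$. On $\{r\geq1\}$ the geometry is bounded, and interior elliptic estimates give $\|u\|_{L^p(r\geq1)}\lesssim\sum_{k\leq n}\|H^ku\|_2\lesssim\|f\|_2$. For $r\leq1$, \eqref{kernel}, the Cauchy--Schwarz inequality and Lemma \ref{lem:bessel}(i) give
\[
|u(r,y)|^2\leq\|f\|_2^2\sum_k|e_k(y)|^2r^{-d}\int_0^1j_{\nu_k}(\rho r)^2d\rho\lesssim r^{2\alpha}\|f\|_2^2.
\]
Since $p$ is admissible, $r^\alpha\in L^p(r\leq1)$. By dilation, $\|\one_{[0,2^j]}(\sqrt H)\|_{2\to p}\lesssim2^{jna_p}$, and (i) follows by summation.

A classical wave with data in $C_c^\infty(\{r>L\})$ stays away from the tip for $|t|\leq L$. It therefore agrees with the solution given by the spectral theorem. This and self-adjointness give the first claim of (ii). Now partition $X$ into $\{r\leq2L\}$ and the cells attached to a maximal $L$-separated subset of $\{r>2L\}$. Each piece has volume $O(L^n)$ and interacts with $O(1)$ others. Then (i) and H\"older's inequality give the second claim. Part (iii) follows from (ii) by a dyadic decomposition of $\widehat F$.
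\end{proof}

For $\varphi\in C_c^\infty((0,\infty))$ we write
\[
U(t)=\varphi(\sqrt H)e^{it\sqrt H}.
\]
Let $|t|\leq T$ and $T\geq1$. Cut off the Fourier transform of $\varphi(|\rho|)e^{it|\rho|}$ smoothly between $2T$ and $3T$, and apply Lemma \ref{lem:mult}. This gives
\begin{equation}\label{local}
U(t)=U^{\rm loc}(t)+O_{L^p\to L^p}(T^{-N})\quad\text{for every }N,
\end{equation}
where $U^{\rm loc}(t)$ has the support property of Lemma \ref{lem:mult}(ii) with $L=3T$.

\section{The parametrix construction}\label{sec:para}

\subsection{The parametrix on the cross section}

We need a form of $e^{-i\sigma\sqrt P}$ that is valid in the presence of conjugate points. For a unit speed geodesic $\gamma$ of $Y$ and $y$ near $\gamma(\sigma)$, put
\[
\Phi_\gamma(\sigma,y)=\big\langle\dot\gamma(\sigma),\exp_{\gamma(\sigma)}^{-1}y\big\rangle_h.
\]
If $\varrho=d_h(y,\gamma(\sigma))$, then in local coordinates
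\begin{equation}\label{dPhi}
\partial_\sigma\Phi_\gamma=-1+O(\varrho),\qquad \partial_y\Phi_\gamma=\dot\gamma(\sigma)^\flat+O(\varrho).
\end{equation}
We identify the geodesics with $\gamma(0)=y'$ with the unit sphere $S_{y'}Y$.

\begin{lemma}\label{lem:Y}
Let $\beta\in C_c^\infty((0,\infty))$, let $b$ be large and let $2\leq\lambda\leq b^{1/4}$. For $|\sigma|\leq2\pi$, the kernel of $\beta(\sqrt P/b)e^{-i\sigma\sqrt P}$ equals
\[
\int_{S_{y'}Y}\int e^{i\mu\Phi_\gamma(\sigma,y)}A(\sigma,y,\gamma,\mu)\,d\mu\,d\gamma+O_N(b^C\lambda^{-N}).
\]
The amplitude is supported where $\mu\sim b$ and $d_h(y,\gamma(\sigma))\lesssim\lambda b^{-1/2}$, and
\[
|\partial_{\sigma,y}^k\partial_\mu^jA|\lesssim_{k,j}b^{d}\,(\lambda^Cb^{1/2})^{|k|}(\lambda^Cb^{-1})^j.
\]
The exponent $C$ depends only on $n$.
\end{lemma}

\begin{proof}
By \cite{See}, $\sqrt P$ is a classical pseudodifferential operator with principal symbol $|\cdot|_h$. We use the global parametrix with complex phase of Laptev, Safarov and Vassiliev \cite{LSV}, with the phase chosen as in \cite{CLV}. On any bounded interval of $\sigma$, it gives the kernel of $e^{-i\sigma\sqrt P}$, modulo a smooth function, as
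\[
\int_{S_{y'}Y}\int_0^\infty e^{i\mu\Phi_\gamma(\sigma,y)-\mu\varrho^2/2}A_0(\sigma,y,\gamma,\mu)\,d\mu\,d\gamma.
\]
Here $A_0$ is a symbol of order $d-1$ in $\mu$, supported where $\varrho$ is as small as we please.

Composition with $\beta(\sqrt P/b)$ is the Fourier multiplier $\beta(-D_\sigma/b)$. Up to an acceptable error, this is an average of translations in $\sigma$ of size at most $\lambda/b$. The smooth remainder contributes an acceptable error, and so does the region $\mu\not\sim b$, by \eqref{dPhi} and non-stationary phase in $\sigma$. Where $\mu\sim b$, the Gaussian factor allows a cutoff to $\varrho\leq\lambda b^{-1/2}$. Finally, we absorb into the amplitude the Gaussian and the factors $e^{i\mu(\Phi_\gamma(\sigma+\sigma_1,y)-\Phi_\gamma(\sigma,y))}$ with $|\sigma_1|\leq\lambda/b$. These obey the stated bounds.
\end{proof}

\subsection{The parametrix away from the tip}

In the region $r\sim R$, over a coordinate patch of $Y$, we use the coordinates
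\begin{equation}\label{coord}
x=(x',x_n)=(Ry,r)\in\R^n,\qquad dx\sim R^d\,dr\,dy.
\end{equation}
Let $\Omega\subset\R^n$ be the product of the patch with $(\frac18,8)$. For $\chi\in C_c^\infty(\Omega)$ write $\chi^R=\chi(\cdot/R)$. Let $\phi(z,\st,\xi)$ be the solution, for small $\st$, of
\[
\partial_\st\phi=|\partial_z\phi|_g,\qquad\phi(z,0,\xi)=z\cdot\xi.
\]

\begin{lemma}\label{lem:X}
Let $\chi,\chi_1\in C_c^\infty(\Omega)$ with $\chi_1=1$ near $\supp\chi$. There is $c>0$ such that, for $R\geq1$ and $|t|\leq cR$,
\[
\chi^RU(t)v=\cF_R(\chi_1^Rv)(\cdot,t)+O_N(R^{-N}\|v\|_2)
\]
uniformly in $x$, where
\begin{equation}\label{FR}
\cF_Rw(x,t)=\int e^{iR\phi(x/R,t/R,\xi)}a_R(x/R,t/R,\xi)\,\widehat w(\xi)\,d\xi.
\end{equation}
The amplitudes $a_R$ form a bounded subset of $C_c^\infty$, and they are supported in $|\st|\leq 2c$ and $|\xi|\sim1$.
\end{lemma}

\begin{proof}
As in \eqref{local}, we may express $U(t)$ through $\cos(t'\sqrt H)$ with $|t'|\leq3cR$. By finite speed of propagation, only the coefficients of $H$ near $\supp\chi^R$ then matter. After dilation by $R$, the claim is the usual Lax parametrix at frequency $R$ for one fixed smooth operator on a closed manifold. See \cite[Chapter 4]{So}, and \cite[Section 2]{BGT} for the spectral cutoff.
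\end{proof}

\section{The local smoothing estimate in a narrow sector}\label{sec:narrow}

\subsection{Two known estimates}

For $S\geq1$, consider operators
\begin{equation}\label{FS}
\cF w(x,t)=\int e^{i(x\cdot\xi+S\psi(x/S,t/S,\xi))}a(x/S,t/S,\xi)\,\widehat w(\xi)\,d\xi,
\end{equation}
where $\psi(z,\st,\xi)$ is real and homogeneous of degree $1$ in $\xi$, and $a$ is supported in $|\st|\lesssim1$, $|\xi|\sim1$.

\begin{definition}\label{def:convex}
A family of pairs $(\psi,a)$ is \emph{uniformly convex} if the following hold uniformly on a neighborhood of fixed size of $\supp a$:
\begin{itemize}
\item $\psi$ and $a$ are bounded with all their derivatives, and $\|\partial^2_{z\xi}\psi\|\leq\frac12$;
\item the cone $\xi\mapsto\partial_{z,\st}(z\cdot\xi+\psi)$ in $\R^{n+1}$ has $n-1$ principal curvatures of one sign, bounded away from zero.
\end{itemize}
\end{definition}

\begin{theorem}[Gan--He--Li--Wu \cite{GHLW}]\label{thm:GHLW}
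Let $n\geq3$, $p=p_n$ and $\varepsilon>0$. For a uniformly convex family there is a constant $C_\varepsilon$ such that, for all $S\geq1$,
\[
\|\cF w\|_{L^p(\R^{n+1})}\leq C_\varepsilon S^{da_p+\varepsilon}\|w\|_{L^p(\R^n)}.
\]
\end{theorem}

This is the frequency-localized form of \cite[Theorem 1.7]{GHLW}. The range proved there contains $p\geq2+\frac8{3n-3}$ for odd $n$ and $p\geq2+\frac8{3n-4}$ for even $n$. It therefore contains $p_n=2+\frac4n$ for every $n\geq3$. The estimate is proved for a whole normalized class of phases at once, which gives the uniformity; see \cite[Section 3, in particular Proposition 3.2]{GHLW}. Compact support of $a$ in $z$ is not needed, since the kernel of \eqref{FS} decays rapidly at distances $\gg S$.

\begin{theorem}[Guth--Wang--Zhang \cite{GWZ}]\label{thm:GWZ}
Cover the $O(S^{-1})$-neighborhood of the cone
\[
\{(\xi_1,\xi_2,\xi_1^2/\xi_2):|\xi_1|\lesssim1,\ \xi_2\sim1\}\subset\R^3
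\]
by boundedly overlapping sectors of aperture $\sim S^{-1/2}$. If $\widehat{G_j}$ is supported in the $j$-th sector, then
\[
\Big\|\sum_jG_j\Big\|_{L^4(\R^3)}\lesssim_\varepsilon S^\varepsilon\Big\|\Big(\sum_j|G_j|^2\Big)^{1/2}\Big\|_{L^4(\R^3)}.
\]
\end{theorem}

This cone is a linear image of a piece of the circular cone treated in \cite{GWZ}.

\subsection{From density to $L^p$ norms}

The waves that we shall meet have controlled density, but they need not have small $L^p$ norm. An estimate in terms of a density is part of the argument in \cite{GHLW}. We derive the version that we need from Theorem \ref{thm:GHLW}, by showing that a suitable chirp turns a density bound into an $L^p$ bound.

Let $S$ be a power of $4$. Let $\tau$ range over the dyadic cubes in $[-1,1]^d$ with side $s_\tau\in[S^{-1/2},1]$ and center $\zeta_\tau$. The cubes of side $S^{-1/2}$ are denoted by $\iota$. Put
\[
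V_\tau=\{x\in\R^n:\ |x'|\leq Ss_\tau,\ |x_n+\zeta_\tau\cdot x'|\leq Ss_\tau^2\}.
\]
Let $\widehat w$ be supported in $\{\xi_n\sim1,\ |\xi'|\leq\xi_n/2\}$. Take $\psi_0\in C_c^\infty((-1,1))$ whose integer translates sum to $1$. Then $w=\sum_\iota w_\iota$, where
\[
\widehat{w_\iota}(\xi)=\widehat w(\xi)\prod_{j=1}^d\psi_0\big(S^{1/2}(\xi_j/\xi_n-\zeta_{\iota,j})\big).
\]
Define
\[
W_S(w)^2=\sup_{\tau,\,x}\frac1{|V_\tau|}\int_{x+V_\tau}\sum_{\iota\subset\tau}|w_\iota|^2.
\]
For a real symmetric $d\times d$ matrix $A$, let $M_A$ be the Fourier multiplier with symbol $e^{iS\xi'\cdot A\xi'/\xi_n}$.

\begin{lemma}\label{lem:chirp}
For each such $w$ there is $A$ with $|A|\leq1$ such that
\[
\|M_Aw\|_p^p\lesssim_\varepsilon S^\varepsilon\,W_S(w)^{p-2}\|w\|_2^2,\qquad2\leq p\leq4.
\]
\end{lemma}

\begin{proof}
Since $M_A$ is unitary, H\"older's inequality reduces the claim to $p=4$. Let $\Theta$ be a Schwartz function on the space of symmetric matrices, with $\widehat\Theta$ compactly supported and $|\Theta|\geq1$ on the unit ball. Put
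\[
G_\iota(x,A)=\Theta(A)M_Aw_\iota(x),\qquad F_\iota=|G_\iota|^2,\qquad F_\tau=\sum_{\iota\subset\tau}F_\iota.
\]
It suffices to bound $\iint|\sum_\iota G_\iota|^4\,dx\,dA$ by $S^\varepsilon W_S(w)^2\|w\|_2^2$.

\textbf{Step 1.} Freeze all variables except $(x_j,x_n,SA_{jj})$. In these three variables the Fourier transform of $G_\iota$ lies within $O(S^{-1})$ of the cone of Theorem \ref{thm:GWZ}, in the sector determined by $\zeta_{\iota,j}$. That theorem extends to $\ell^2$-valued functions by Khintchine's inequality. Applying it for $j=1,\dots,d$ in turn, we get
\begin{equation}\label{sq}
\iint\Big|\sum_\iota G_\iota\Big|^4dx\,dA\lesssim S^\varepsilon\iint\Big|\sum_\iota F_\iota\Big|^2dx\,dA.
\end{equation}

\textbf{Step 2.} We estimate the right side by orthogonality, adapting the proof of \cite[Lemma 1.4]{GWZ}. Let $\widehat F_\iota(k,A)$ be the Fourier transform in $x$. Write $L_k(\zeta)=k'-k_n\zeta$ and
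\[
\tau^*=\big\{k:\ |L_k(\zeta_\tau)|\leq C_0(Ss_\tau)^{-1},\ |k_n|\leq C_0(Ss_\tau^2)^{-1}\big\}.
\]
For $C_0$ large, $\widehat F_\iota(k,A)=0$ unless $k\in\iota^*$. On the support of $\widehat{w_\iota}$ we have, with $\zeta=\zeta_\iota$,
\[
\xi'\otimes\xi'/\xi_n=B_\zeta(\xi)+O(S^{-1}),\qquad B_\zeta(\xi)=\zeta\otimes\xi'+\xi'\otimes\zeta-\xi_n\,\zeta\otimes\zeta.
\]
Since $B_\zeta$ is linear, the Fourier transform of $\widehat F_\iota(k,\cdot)$ in $A$ is supported within $O(1)$ of $SB_\zeta(k)$. Now $B_\zeta(k)-B_{\tilde\zeta}(k)$ is the symmetric part of $(\zeta-\tilde\zeta)\otimes(L_k(\zeta)+L_k(\tilde\zeta))$. The norm of this matrix is comparable to the product of the lengths of the two vectors. Hence, with $\tilde\zeta=\zeta_{\tilde\iota}$, the functions $\widehat F_\iota(k,\cdot)$ and $\widehat F_{\tilde\iota}(k,\cdot)$ are orthogonal in $L^2(dA)$ unless
\begin{equation}\label{interact}
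|\zeta-\tilde\zeta|\,|L_k(\zeta)+L_k(\tilde\zeta)|\lesssim S^{-1}.
\end{equation}

Fix $k$, and let $\mathcal M(k)$ be the set of maximal cubes among those with $k\in\tau^*$. Then $\sum_\iota\widehat F_\iota(k,A)=\sum_{\tau\in\mathcal M(k)}\widehat F_\tau(k,A)$. We claim that each cube of $\mathcal M(k)$ of side $s$ is linked by \eqref{interact} to only $O(1)$ cubes of $\mathcal M(k)$ of the same side.

This is clear if $s=1$. It is also clear if $|k_n|\geq c(Ss^2)^{-1}$, since then all these cubes lie within $O(s)$ of $k'/k_n$. In the remaining case, with $c$ small, the parent of $\tau$ violates the first inequality in the definition of $\tau^*$. Thus $|L_k(\zeta)|\gtrsim(Ss)^{-1}$ on $\tau$. In the identity
\[
2L_k(\zeta)=\big(L_k(\zeta)+L_k(\tilde\zeta)\big)+k_n(\tilde\zeta-\zeta),
\]
one of the two terms on the right is therefore $\gtrsim(Ss)^{-1}$. If it is the first, \eqref{interact} gives $|\zeta-\tilde\zeta|\lesssim s$. If it is the second, \eqref{interact} gives $|\zeta+\tilde\zeta-2k'/k_n|\lesssim s$. This proves the claim.

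There are $O(\log2S)$ side lengths. Let $|\cdot|_\tau$ be the norm with unit ball $V_\tau$, and put $\varpi_\tau=|V_\tau|^{-1}(1+|x|_\tau)^{-n-1}$. The box $\tau^*$ is dual to $V_\tau$, so Plancherel's theorem gives
\begin{equation}\label{orth}
\begin{split}
\iint\Big|\sum_\iota F_\iota\Big|^2&\lesssim\log(2S)\sum_\tau\iint_{k\in\tau^*}|\widehat F_\tau(k,A)|^2dk\,dA\\
&\lesssim\log(2S)\sum_\tau\int\|F_\tau(\cdot,A)*\varpi_\tau\|_2^2\,dA.
\end{split}
\end{equation}

\textbf{Step 3.} Put $z(\zeta)=S(2A\zeta,-\zeta\cdot A\zeta)$. Then
\[
S\xi'\cdot A\xi'/\xi_n=z(\zeta)\cdot\xi+S(\xi'-\xi_n\zeta)\cdot A(\xi'-\xi_n\zeta)/\xi_n.
\]
So $M_A$ acts on $w_\iota$ as a translation by $z(\zeta_\iota)$, followed by convolution with a kernel bounded by $C_N\langle A\rangle^{C_N}|V_\iota|^{-1}(1+|x|_\iota)^{-N}$. If $\iota\subset\tau$, then $V_\iota\subset CV_\tau$. Also $z(\zeta_\iota)-z(\zeta_\tau)\in C\langle A\rangle V_\tau$, because
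\[
(\zeta_\tau,1)\cdot\big(z(\zeta_\iota)-z(\zeta_\tau)\big)=-S(\zeta_\iota-\zeta_\tau)\cdot A(\zeta_\iota-\zeta_\tau).
\]
It follows that
\[
\|F_\tau(\cdot,A)*\varpi_\tau\|_\infty\lesssim|\Theta(A)|^2\langle A\rangle^C\Big\|\sum_{\iota\subset\tau}|w_\iota|^2*\varpi_\tau\Big\|_\infty\lesssim W_S(w)^2.
\]
On the other hand, $\|F_\tau(\cdot,A)*\varpi_\tau\|_1\lesssim|\Theta(A)|^2\sum_{\iota\subset\tau}\|w_\iota\|_2^2$. Hence \eqref{orth} is $\lesssim\log^2(2S)\,W_S(w)^2\|w\|_2^2$. Together with \eqref{sq}, this proves the lemma.
\end{proof}

\subsection{Lorentz rescaling}

We return to the scale $R$ of \eqref{FR}. For a unit vector $\omega\in\R^n$ and $R^{-1/2}\leq s\leq1$, put
\[
V(x_*,\omega,s)=\{x:\ |x-x_*|\leq Rs,\ |\omega\cdot(x-x_*)|\leq Rs^2\}.
\]
A \emph{sector multiplier with direction $\omega$} is a smooth function $m$ supported in
\[
\{|\xi|\sim1,\ |\xi/|\xi|-\omega|\lesssim R^{-1/2}\}
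\]
with $|(\omega\cdot\partial_\xi)^j\partial_\xi^km|\lesssim R^{|k|/2}$. The implicit constants are fixed and large. The kernel of $m(D)$ decays rapidly off $V(0,\omega,R^{-1/2})$. Define
\[
\cW_R(w)^2=\sup\frac1{|V|}\int_V\sum_i|m_i(D)w|^2.
\]
The supremum is over all boxes $V=V(x_*,\omega,s)$ and all families of sector multipliers whose directions are $R^{-1/2}$-separated and within $s$ of $\omega$.

\begin{proposition}\label{prop:narrow}
Let $c$ in Lemma \ref{lem:X} be small enough. Let $R^{-1/2}\leq\theta\lesssim1$, and let $\widehat w$ be supported in $\{|\xi|\sim1,\ |\xi'|\lesssim\theta\}$. Then
\[
\iint|\cF_Rw|^{p_n}\,dx\,dt\lesssim_\varepsilon R^{1+\varepsilon}(R\theta^2)^{\frac{n-2}n}\,\cW_R(w)^{\frac4n}\,\|w\|_2^2.
\]
\end{proposition}

\begin{proof}
We use the standard rescaling, as in \cite{BHS}. Change $\theta$ by a constant factor so that $\theta\leq1$ and $S=R\theta^2$ is a power of $4$. Split $w$ smoothly into $O(1)$ angular pieces and rotate the coordinates. We may then assume that $\widehat w$ is supported in $\{\xi_n\sim1,\ |\xi'|\leq\theta\xi_n/2\}$.

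Replace $z$ by the coordinate $Z=\partial_\xi\phi(z,\st,(0,1))$, which is possible for small $\st$. By homogeneity, $\phi=Z\cdot\xi+\psi(Z,\st,\xi)$, where $\psi$ vanishes at $\st=0$ and vanishes to second order on $\xi'=0$. Moreover, $\partial_\st\psi(Z,0,\xi)$ differs from $|\xi|_g$ by a linear function of $\xi$. Put
\[
\xi=(\theta\eta',\eta_n),\qquad\tilde x=(R\theta Z',RZ_n),\qquad\tilde t=\theta^2t,\qquad\tilde w(x)=w(x'/\theta,x_n).
\]
Then $R\phi=\tilde x\cdot\eta+S\psi_\theta(\tilde x/S,\tilde t/S,\eta)$, where
\[
\psi_\theta(z,\st,\eta)=\theta^{-2}\psi\big((\theta z',\theta^2z_n),\st,(\theta\eta',\eta_n)\big).
\]
The functions $\psi_\theta$ are bounded with all derivatives, uniformly in $\theta$, and they vanish at $\st=0$. At $\st=0$, the Hessian of $\partial_\st\psi_\theta$ in $\eta'$ is the Hessian of $|\xi|_g$ in $\xi'$, which is positive definite. So, for $c$ small, $\cF_Rw(x,t)=\cF\tilde w(\tilde x,\tilde t)$ with $\cF$ in a uniformly convex family.

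The phases $\psi_\theta-\eta'\cdot A\eta'/\eta_n$, $|A|\leq1$, still form a uniformly convex family, since the added term does not depend on $(z,\st)$. Write $\cF\tilde w=(\cF M_{-A})M_A\tilde w$, and note that $p=p_n\leq4$. Theorem \ref{thm:GHLW} and Lemma \ref{lem:chirp} give
\[
\|\cF\tilde w\|_p^p\lesssim S^{dpa_p+\varepsilon}\,W_S(\tilde w)^{p-2}\|\tilde w\|_2^2.
\]
Under the rescaling, $V_\tau$ corresponds to a box with $s\sim\theta s_\tau$ and $\omega$ parallel to $(\theta\zeta_\tau,1)$. The cutoffs defining $\tilde w_\iota$ correspond to sector multipliers. Hence $W_S(\tilde w)\lesssim\cW_R(w)$. The spatial Jacobians on the two sides cancel, and $dt=(R/S)\,d\tilde t$. Since $dpa_p=1+\frac{n-2}n$ and $p-2=\frac4n$, the proposition follows.
\end{proof}

\section{The density of a wave that has passed the tip}\label{sec:loc}

In this section $\varepsilon>0$ is fixed, $T$ is large, $|t|\lesssim T$, and
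\begin{equation}\label{range}
T^\varepsilon\leq b\lesssim\min(R,R'),\qquad R,R'\lesssim T,\qquad M=\max(1,R/R').
\end{equation}
Let $\lambda=T^{\varepsilon_1}$, where $\varepsilon_1>0$ is as small as we wish compared with $\varepsilon$. We write $A\lessapprox B$, or $A=O^*(B)$, if $|A|\lesssim\lambda^CB$ with $C$ depending only on $n$. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$. We use the measure $dr\,dy$ and the coordinates \eqref{coord}, and we study
\[
\cU(t)=\chi^R\,U(t)\,\beta(\sqrt P/b)\,\one_{\{R'\leq r\leq2R'\}},
\]
where $\chi\in C_c^\infty(\Omega)$ and $\beta\in C_c^\infty((0,\infty))$. This operator is bounded on $L^2$. The next proposition bounds the set of points from which a given box in phase space can be reached.

\begin{proposition}\label{prop:E}
For each box $V=V(x_*,\omega,s)$ there is a set $E\subset[R',2R']\times Y$ with
\begin{equation}\label{volE}
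|E|\lessapprox M^2\,Rs^2\,(s+b^{-1})\,\min(1,Rs/b)^{d-1}
\end{equation}
and with the following property. For every sector multiplier $m$ with direction within $s$ of $\omega$, the kernel of $m(D)\cU(t)$ is negligible on $V\times E^c$.
\end{proposition}

\begin{proof}
We may assume $s\leq\lambda^{-C_1}$ with $C_1$ large. Otherwise we cover the directions and the box by $O^*(1)$ caps and boxes of this smaller size, and take the union of the resulting sets. Put $\kappa=s+b^{-1/2}$. Then all quantities $O^*(\kappa)$ below are small, and
\begin{equation}\label{kappa}
b\kappa\lesssim Rs,\qquad b\kappa^2\lesssim Rs^2,\qquad\min(R,R')^{-1/2}\leq M^{1/2}s.
\end{equation}

\textbf{Step 1: The definition of $E$.}
Insert Lemma \ref{lem:bessel}(iv) and its complex conjugate into \eqref{kernel}. The errors are negligible after summation in $k$, since $r,r'\gtrsim T^\varepsilon$. The main term involves $\beta(\sqrt P/b)e^{-i(\sigma-\sigma')\sqrt P}$, to which we apply Lemma \ref{lem:Y} with $\mu=\rho\zeta$. Up to a negligible error, the kernel of $\cU(t)$ is
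\[
\frac{\chi^R(rr')^{1/2}}{4\pi^2}\int e^{i\rho\Psi}\rho^2\varphi(\rho)\chi_0(\sigma)\chi_0(\sigma')A(\sigma-\sigma',y,\gamma,\rho\zeta)\,d\rho\,d\zeta\,d\sigma\,d\sigma'\,d\gamma,
\]
where $\gamma(0)=y'$ and
\[
\Psi=t+r\sin\sigma-r'\sin\sigma'+\zeta\Phi,\qquad\Phi=\Phi_\gamma(\sigma-\sigma',y).
\]
On the support of the integrand,
\begin{equation}\label{C1}
\zeta\sim b,\qquad|\sigma|,|\sigma'|\leq\tfrac{3\pi}4,\qquad d_h(y,\gamma(\sigma-\sigma'))\lessapprox b^{-1/2}.
\end{equation}

By \eqref{dPhi}, $\partial_\sigma\Psi=r\cos\sigma-\zeta+O^*(b^{1/2})$. The higher $\sigma$-derivatives of $\Psi$ are $O(R)$, and each $\sigma$-derivative of the amplitude costs $O^*(b^{1/2})$. The corresponding statements hold for $\sigma'$, with $r'$ and $R'$. Since $b\lesssim\min(R,R')$, integration by parts in $\sigma$ and $\sigma'$ lets us insert smooth cutoffs to
\begin{equation}\label{C2}
|r\cos\sigma-\zeta|\lessapprox R^{1/2},\qquad|r'\cos\sigma'-\zeta|\lessapprox R'^{1/2}.
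\end{equation}

Next, freeze the integration variables and put
\[
\Xi=\big(R^{-1}\zeta\,\dot\gamma(\sigma-\sigma')^\flat,\ \sin\sigma\big)\in\R^n.
\]
By \eqref{C2}, $|\Xi|\sim1$. As a function of $x=(Ry,r)$, the integrand is $e^{i\rho x\cdot\Xi}$ times a function each of whose derivatives costs $O^*(R^{-1/2})$. This follows from \eqref{dPhi}, \eqref{C1} and $b^{1/2}/R\lesssim R^{-1/2}$. Therefore, after applying $m(D)$, we may also insert a smooth cutoff to
\begin{equation}\label{C3}
\big|\Xi/|\Xi|-\omega\big|\lessapprox s.
\end{equation}

The inserted cutoffs do not depend on $\rho$, and each of their $\zeta$-derivatives costs $O(\min(R,R')^{-1/2})$. The phase $\rho\Psi$ is linear in $\zeta$ and in $\rho$ separately. We integrate by parts first in $\zeta$ and then in $\rho$. What remains, up to a negligible error, is the region
\begin{equation}\label{C4}
|\Phi|\lessapprox b^{-1}+M^{1/2}s,\qquad|\Psi|\lessapprox1.
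\end{equation}

Finally, the kernel of $m(D)$ is negligible outside the $\lambda$-dilate of $V(0,\omega,s)$. So only the points $x=(Ry,r)\in\supp\chi^R$ with
\begin{equation}\label{C5}
|x-x_*|\lessapprox Rs,\qquad|\omega\cdot(x-x_*)|\lessapprox Rs^2
\end{equation}
affect the values on $V$. Call $(r,y,r',\gamma,\sigma,\sigma',\zeta)$ a \emph{configuration} if it satisfies \eqref{C1}--\eqref{C5}. Let $E$ be the set of points $(r',\gamma(0))$ that come from configurations. It has the required property, and it remains to prove \eqref{volE}.

\textbf{Step 2: The number of relevant geodesics.}
Consider two configurations, the second marked with the subscript $0$. By \eqref{C5}, $|r-r_0|\lessapprox Rs$ and $|y-y_0|\lessapprox s$. The points $\bar y=\gamma(\sigma-\sigma')$ and $\bar y_0$ are thus within $O^*(\kappa)$ of each other. By \eqref{C2},
\[
\Xi_n^2+(R/r)^2|\Xi'|^2_{h(\bar y)}=\sin^2\sigma+(\zeta/r)^2=1+O^*(s).
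\]
Replacing $(r,\bar y)$ by $(r_0,\bar y_0)$ on the left changes it by $O^*(s+\kappa b^2/R^2)=O^*(s)$. So $\Xi$ and $\Xi_0$ both have length $1+O^*(s)$ in one and the same norm, and \eqref{C3} gives $|\Xi-\Xi_0|\lessapprox s$. Using \eqref{kappa} and \eqref{C2} again, we obtain
\begin{equation}\label{close}
|\zeta-\zeta_0|\lessapprox\min(Rs,b),\qquad|\sigma-\sigma_0|\lessapprox s,
\end{equation}
and $|\dot\gamma(\sigma-\sigma')-\dot\gamma_0(\sigma_0-\sigma_0')|\lessapprox\min(1,Rs/b)$.

Consequently the points $(\bar y,\dot\gamma(\sigma-\sigma'))$ of the unit sphere bundle of $Y$ that come from configurations can be covered by
\begin{equation}\label{count}
O^*\Big(\big(\kappa^{-1}\min(1,Rs/b)\big)^{d-1}\Big)
\end{equation}
balls of radius $\kappa$. Fix one of these balls, and a reference configuration in it, marked with the subscript $0$. It suffices to show that this ball contributes to $E$ a set of measure
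\begin{equation}\label{oneball}
O^*\big(\kappa^{d-1}M^2Rs^2(s+b^{-1})\big).
\end{equation}

\textbf{Step 3: Reduction to the plane.}
Use Fermi coordinates $(\ell,y_\perp)\in\R\times\R^{d-1}$ along a bounded segment of $\gamma_0$. They define an immersion of a fixed cylinder into $Y$, and we lift nearby geodesics to this cylinder. The metric is $d\ell^2+|dy_\perp|^2+O(|y_\perp|^2)$. Choose the origin of $\ell$ so that $\ell(y_0)=\sigma_0$.

For a configuration in our ball, the smoothness of the geodesic flow gives $|y_\perp|+|\dot y_\perp|\lessapprox\kappa$ along $\gamma$. Hence $\dot\ell=1+O^*(\kappa^2)$. Write
\[
\ell=\ell(y),\qquad\ell'=\ell(y'),\qquad\vartheta=\ell-\sigma,\qquad\vartheta'=\ell'-\sigma'.
\]
Then
\[
\Phi=\ell-\ell(\bar y)+O^*(\kappa^2)=\vartheta-\vartheta'+O^*(\kappa^2).
\]
By \eqref{close}, $|\vartheta|\lessapprox s$. So \eqref{C4} and \eqref{kappa} give
\begin{equation}\label{theta}
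|\vartheta'|\lessapprox\Lambda:=M^{1/2}(s+b^{-1})
\end{equation}
and
\begin{equation}\label{front}
t+(r\sin\sigma+\zeta\vartheta)-(r'\sin\sigma'+\zeta\vartheta')=O^*(Rs^2).
\end{equation}

The first bracket is essentially constant. Indeed, Taylor's formula, \eqref{C2} and \eqref{close} show that
\begin{align*}
r\sin\sigma+\zeta\vartheta-r_0\sin\sigma_0
&=(r-r_0)\sin\sigma_0+\zeta_0(\sigma-\sigma_0)+\zeta_0\vartheta+O^*(Rs^2)\\
&=(r-r_0)\sin\sigma_0+\zeta_0\big(\ell(y)-\ell(y_0)\big)+O^*(Rs^2)\\
&=\Xi_0\cdot(x-x_0)+O^*(b\kappa s+Rs^2).
\end{align*}
By \eqref{C3}, \eqref{C5} and \eqref{kappa}, this is $O^*(Rs^2)$. For given $(r',\ell')$, define the function of one real variable
\[
q(\upsilon)=r'\sin(\ell'-\upsilon)+\zeta_0\upsilon-t-r_0\sin\sigma_0.
\]
We have $|\zeta-\zeta_0||\vartheta'|\lessapprox\min(Rs,b)\Lambda\lesssim M^{1/2}Rs^2$. So \eqref{front}, \eqref{C2} and \eqref{close} yield
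\begin{equation}\label{q}
|q(\vartheta')|\lessapprox D:=M^{1/2}Rs^2,\qquad|\dot q(\vartheta')|\lessapprox L:=Rs+R'^{1/2}.
\end{equation}

\textbf{Step 4: The area bound.}
Regard $(r',\ell')$ as polar coordinates in the plane; by \eqref{theta}, $|\ell'|<\pi$. Let $E_2$ be the set of points for which \eqref{q} holds with some $\vartheta'$ satisfying \eqref{theta}. Since $|\ddot q|\lesssim R'$, for each point of $E_2$ the inequalities $|q(\upsilon)|\lessapprox D$ and $|\dot q(\upsilon)|\lessapprox L$ persist on an interval about $\vartheta'$ of length
\[
\Delta=\min(D/L,\ L/R').
\]
For fixed $\upsilon$, these two inequalities define a rectangle of area $O^*(DL)$. Integrating over $|\upsilon|\lessapprox\Lambda+\Delta$, we get
\[
\operatorname{area}(E_2)\lessapprox DL\,(1+\Lambda/\Delta)\leq DL+\Lambda L^2+\Lambda R'D.
\]
Now $L\lesssim MR's$ and $L^2\lesssim MR'Rs^2$. Therefore
\[
\operatorname{area}(E_2)\lessapprox R'M^{3/2}Rs^2(s+b^{-1}).
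\]
Dividing by $R'$ gives the measure of $E_2$ with respect to $dr'\,d\ell'$. The transverse coordinate of $y'$ is $O^*(\kappa)$, so \eqref{oneball} follows. Multiplying by \eqref{count}, we obtain \eqref{volE}.
\end{proof}

\begin{corollary}\label{cor:density}
Let $v_0$ be supported in $[R',2R']\times Y$. Up to an error $O(T^{-N}\|v_0\|_2)$ in $L^2\cap L^\infty$, the function $\cU(t)v_0$ equals a function $w$ with $\widehat w$ supported in $\{|\xi|\sim1,\ |\xi'|\lesssim b/R\}$. Moreover,
\begin{align}
\cW_R(w)&\lessapprox M(R/b)^{\frac{n-2}2}\|v_0\|_\infty&&\text{if }b\geq R^{1/2},\label{D1}\\
\|w\|_\infty&\lessapprox Mb^{\frac{n-2}2}\|v_0\|_\infty&&\text{if }b\leq R^{1/2},\label{D2}\\
\|w\|_\infty&\lessapprox MR^{d/2}\|v_0\|_\infty&&\text{in both cases.}\label{D3}
\end{align}
\end{corollary}

\begin{proof}
The function $U(t)\beta(\sqrt P/b)v_0$ is reproduced by $\tilde\varphi(\sqrt H)$ and by $\tilde\beta(\sqrt P/b)$, for slightly larger cutoffs $\tilde\varphi,\tilde\beta$. The first localizes to $|\xi|\sim1$, by Lemma \ref{lem:X} with $t=0$. The second is a semiclassical pseudodifferential operator on $Y$, which localizes to $R|\xi'|\lesssim b$. This gives the first statement.

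Let $V$ and $\{m_i\}$ be as in the definition of $\cW_R$. By Proposition \ref{prop:E} we may replace $v_0$ by $\one_Ev_0$, with one set $E$ for all $i$. Since $\sum_i|m_i|^2\lesssim1$, we have, up to negligible terms,
\[
\int_V\sum_i|m_i(D)w|^2dx\lesssim R^d\|\one_Ev_0\|_2^2\leq R^d|E|\,\|v_0\|_\infty^2.
\]
Here $|V|\sim(Rs)^dRs^2$. If $b\geq R^{1/2}$ then $b^{-1}\leq s$, and \eqref{D1} follows from \eqref{volE}.

If $b\leq R^{1/2}$, then $w=m_+(D)w+m_-(D)w$ for two sector multipliers with directions $(0,\pm1)$. Apply Proposition \ref{prop:E} with $s=R^{-1/2}$ and any $x_*$. We get $|E|\lessapprox M^2/b$. By the first statement and Bernstein's inequality, $\cU(t)$ maps $L^2(dr\,dy)$ to $L^\infty$ with norm $O(b^{d/2})$. Hence $|w(x_*)|\lessapprox b^{d/2}(M^2/b)^{1/2}\|v_0\|_\infty$, which is \eqref{D2}.

For $b\leq R^{1/2}$, \eqref{D3} follows from \eqref{D2}. For $b\geq R^{1/2}$, $w$ is a sum of $O((b/R^{1/2})^d)$ pieces $m(D)w$. Each is bounded by $C\cW_R(w)$, since $|m(D)w|^2$ is controlled by its weighted averages over boxes with $s=R^{-1/2}$. As $b\lesssim R$, \eqref{D3} follows from \eqref{D1}.
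\end{proof}

\section{The frequency-localized estimates}\label{sec:main}

The upper bounds in Section 1 are consequences of the following proposition.

\begin{proposition}\label{prop:main}
Let $p\geq2$ be admissible and let $\varepsilon>0$. For all $T\geq1$,
\begin{align}
\|U(t)f\|_{L^p([-T,T]\times X)}&\lesssim T^{\delta(p)+\frac1p+\varepsilon}\|f\|_{L^p(X)},\label{main1}\\
\sup_{|t|\leq T}\|U(t)f\|_{L^p(X)}&\lesssim T^{da_p+\varepsilon}\|f\|_{L^p(X)}.\label{main2}
\end{align}
\end{proposition}

By Lemma \ref{lem:mult} we may take $T$ large. We allow losses $T^{C\varepsilon}$. The exponent $\delta(p)+\frac1p$ equals $\frac12$ at $p=2$ and equals $da_p$ for $p\geq p_n$. It is linear in $1/p$ between $2$ and $p_n$. So, by interpolation, a piece $\mathcal T(t)$ of $U(t)$ that is uniformly bounded on $L^2$ satisfies \eqref{main1} and \eqref{main2} for all $p\geq2$, provided that
\begin{equation}\label{two}
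\begin{split}
\|\mathcal T(t)f\|_{L^{p_n}([-T,T]\times X)}&\lesssim T^{da_{p_n}+C\varepsilon}\|f\|_{p_n},\\
\sup_{|t|\leq T}\|\mathcal T(t)f\|_\infty&\lesssim T^{\frac d2+C\varepsilon}\|f\|_\infty.
\end{split}
\end{equation}
Only the second of these is needed for \eqref{main2}.

Let $C_2$ be a large constant. By \eqref{local}, it suffices to estimate the operators
\begin{equation}\label{far}
\one_{\{R\leq r\leq2R\}}U(t)\one_{\{R/2\leq r\leq4R\}},\qquad R\geq C_2T,
\end{equation}
uniformly in $R$, and the operator
\begin{equation}\label{near}
\one_{\{r\leq C_2T\}}U(t)\one_{\{r\leq2C_2T\}}.
\end{equation}
Indeed, the corresponding pieces of $U^{\rm loc}(t)$ can be summed in $\ell^p$ over dyadic $R$.

\subsection{Part I: The case that $r\gg T$}

For \eqref{far}, Lemma \ref{lem:X} applies on the whole interval $|t|\leq T$. The phase is
\[
R\phi(x/R,t/R,\xi)=x\cdot\xi+T\psi_R(x/T,t/T,\xi),
\]
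where $\psi_R(z,\st,\xi)=\frac RT\phi(\frac TRz,\frac TR\st,\xi)-z\cdot\xi$. For $|\st|\lesssim1$ we have
\[
\psi_R=\st|\xi|_{g(Tz/R)}+O(T/R),
\]
together with all derivatives. For $C_2$ large these phases form a uniformly convex family, and Theorem \ref{thm:GHLW} gives the first bound in \eqref{two}. The second is the usual bound from \cite{SSS}: the amplitude splits into $O(T^{d/2})$ sectors of aperture $T^{-1/2}$, and each gives a kernel with bounded $L^1$ norm.

\medskip
To treat \eqref{near}, we use a smooth partition of unity
\[
1=\beta_0(\sqrt P/T^\varepsilon)+\sum_{b}\beta(\sqrt P/b),\qquad b=2^jT^\varepsilon,\ j\geq1,
\]
with $\beta_0\in C_c^\infty(\R)$ and $\beta\in C_c^\infty((0,\infty))$.

\subsection{Part II: The case that $r\lesssim T$ and $\sqrt P\lesssim T^\varepsilon$}

At the cost of $T^{C\varepsilon}$, we may consider one mode $f(r)e_k(y)$ with $\nu=\nu_k\lesssim T^\varepsilon$. We can write $j_\nu(x)=\sum_\pm e^{\pm ix}\tilde c_\pm(x)$ with
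\[
|(x\partial_x)^l\tilde c_\pm(x)|\lesssim(1+\nu)^C\min(1,x)^{\nu_0+\frac12},\qquad l\leq2.
\]
For $x\geq(1+\nu)^2$ this is Lemma \ref{lem:bessel}(iii). For $x\leq2(1+\nu)^2$ it follows from Lemma \ref{lem:bessel}(i) and $xJ_\nu'=\nu J_\nu-xJ_{\nu+1}$.

Let $\varpi(r)=r^\alpha$ for $r\leq1$ and $\varpi(r)=r^{-d/2}$ for $r\geq1$. Two integrations by parts in \eqref{kernel} show that the radial part $u$ of the solution satisfies
\[
|u(t,r)|\lesssim T^{C\varepsilon}\varpi(r)\sum_\pm G(t\pm r),
\]
where
\[
G(t)=\sum_\pm\int_0^{2C_2T}\langle t\pm r'\rangle^{-2}\varpi(r')|f(r')|\,r'^d\,dr'.
\]
H\"older's inequality on $r'\leq1$ and Young's inequality on $r'\geq1$ give
\[
\|G\|_{L^p(\R)}+\|G\|_{L^\infty(\R)}\lesssim T^{da_p}\|f\|_{L^p(r^ddr)}.
\]
Since $p$ is admissible, $\varpi\in L^p((0,1),r^ddr)$. Also $\varpi(r)r^{d/p}\leq1$ for $r\geq1$. These two facts give \eqref{main2}. Integrating first in $t$, and using
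\[
\|\varpi\|_{L^p((0,C_2T),r^ddr)}\lesssim T^\varepsilon\max(1,T^{\frac1p-da_p}),
\]
we bound the space-time norm by $T^{\max(da_p,1/p)+C\varepsilon}\|f\|_p$. This gives \eqref{main1}, because $\max(da_p,\frac1p)\leq\delta(p)+\frac1p$.

\subsection{Part III: The case that $r\lesssim T$ and $\sqrt P\sim b\geq T^\varepsilon$}

Where $\min(r,r')\leq cb$, with $c$ small, Lemma \ref{lem:bessel}(i) and Stirling's formula show that the kernel of $U(t)\beta(\sqrt P/b)$ on $X$ is $O(b^{-N})$. We discard this part and decompose dyadically in $r$ and $r'$. There remain $O(\log^3T)$ triples $(R,R',b)$, all satisfying \eqref{range}. It suffices to prove \eqref{two} for each operator $\cU(t)$ of Section \ref{sec:loc}. We choose $\varepsilon_1$ so small that all factors $\lambda^C$ are at most $T^\varepsilon$.

Let $v_0$ be supported in $[R',2R']\times Y$, and put $v(t)=U(t)\beta(\sqrt P/b)v_0$. Apply Plancherel's theorem in $t$ to each mode of \eqref{kernel}. With Lemma \ref{lem:bessel}(ii), this gives the local energy estimate
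\begin{equation}\label{LE}
\int_\R\|v(t)\|^2_{L^2(r\leq8R)}\,dt\lesssim R\|v_0\|_2^2.
\end{equation}
We claim that
\begin{equation}\label{restricted}
\int_{-T}^T\|\chi^Rv(t)\|_{p_n}^{p_n}\,dt\lesssim T^{C\varepsilon}\big(MR^{d/2}\|v_0\|_\infty\big)^{\frac4n}\|v_0\|_2^2.
\end{equation}

\textbf{Case 1}. $b\leq R^{1/2}$. By \eqref{D2} and \eqref{LE}, the left side is at most
\[
CT^{C\varepsilon}\big(MR^{\frac{n-2}4}\|v_0\|_\infty\big)^{\frac4n}R\|v_0\|_2^2.
\]
This is \eqref{restricted}, since $\frac{n-2}n+1=\frac{2d}n$.

\textbf{Case 2}. $b\geq R^{1/2}$. Cover $[-T,T]$ by consecutive intervals $I$ of length $cR$. By \eqref{LE} there are times $t_I\in I$ with
\[
\sum_I\|v(t_I)\|^2_{L^2(r\leq8R)}\lesssim\|v_0\|_2^2.
\]
We have $v(t)=\tilde\varphi(\sqrt H)e^{i(t-t_I)\sqrt H}v(t_I)$. By Lemma \ref{lem:X}, on $I$ the function $\chi^Rv$ equals $\cF_R(\chi_1^Rv(t_I))(\cdot,t-t_I)$, up to a negligible error. Apply Corollary \ref{cor:density}, with $\chi_1$ in place of $\chi$, and then Proposition \ref{prop:narrow} with $\theta=b/R$. The factor $R^d$ from \eqref{coord} appears on both sides, and we get
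\begin{multline*}
\int_I\|\chi^Rv(t)\|_{p_n}^{p_n}dt\\
\lesssim T^{C\varepsilon}R\,(R\theta^2)^{\frac{n-2}n}\big(M\theta^{-\frac{n-2}2}\|v_0\|_\infty\big)^{\frac4n}\Big(\|v(t_I)\|^2_{L^2(r\leq8R)}+T^{-N}\|v_0\|_2^2\Big).
\end{multline*}
The powers of $\theta$ cancel. Summation over $I$ proves \eqref{restricted}.

\medskip
Now let $p=p_n$ and $\|v_0\|_p=1$. Split $v_0$ according to the dyadic size of $|v_0|$. The parts where $|v_0|>T^K$ or $|v_0|<T^{-K}$ have $L^2$ norm smaller than any prescribed power of $T^{-1}$, if $K$ is large. They are handled by Lemma \ref{lem:mult}(i). Each of the other $O(\log T)$ parts satisfies $\|\cdot\|_\infty^{p-2}\|\cdot\|_2^2\lesssim1$. So \eqref{restricted} gives
\[
\|\cU(t)v_0\|_{L^p(dt\,dr\,dy)}\lesssim T^{C\varepsilon}M^{2a_p}R^{da_p}\|v_0\|_{L^p(dr\,dy)}
\]
on $|t|\leq T$. By \eqref{D3}, the same inequality holds for $p=\infty$. By \eqref{weights}, the corresponding norm on $L^p(X)$ is at most a constant times $T^{C\varepsilon}M^{2a_p}R'^{da_p}$. Since $d\geq2$,
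\[
M^{2a_p}R'^{da_p}\leq(MR')^{da_p}=\max(R,R')^{da_p}\lesssim T^{da_p}.
\]
This proves \eqref{two} and completes the proof of Proposition \ref{prop:main}. \qed

\section{The proofs of Theorems \ref{thm:LS}, \ref{thm:BR} and \ref{thm:fixed}}\label{sec:thms}

\begin{proof}[The proof of Theorems \ref{thm:LS} and \ref{thm:fixed}]
By duality and dilation, it suffices in Theorem \ref{thm:fixed} to take $p\geq2$ and $t=\pm1$. Choose $\varphi$ with $\sum_{j\in\Z}\varphi(2^{-j}\rho)=1$ for $\rho>0$, and let $\tilde\varphi\in C_c^\infty((0,\infty))$ equal $1$ on $\supp\varphi$.

Let $j\geq1$. By Lemma \ref{lem:mult}(iii) and dilation, $\tilde\varphi(2^{-j}\sqrt H)(1+H)^{-\delta/2}$ has $L^p$ norm $O(2^{-j\delta})$. By Proposition \ref{prop:main} with $T=2^j$ and dilation, $\varphi(2^{-j}\sqrt H)e^{it\sqrt H}$ maps $L^p(X)$ to $L^p([0,1]\times X)$ with norm $O(2^{j(\delta(p)+\varepsilon)})$. At a fixed time $|t|\leq1$ its norm is $O(2^{j(da_p+\varepsilon)})$. So the terms with $j\geq1$ can be summed.

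For $j\leq0$, write $e^{it\rho}=1+(e^{it\rho}-1)$. The terms with $1$ sum to an even multiplier in $C_c^\infty(\R)$. Each of the other terms has $L^p$ norm $O(2^j)$, uniformly for $|t|\leq1$. Both facts are covered by Lemma \ref{lem:mult}(iii) and dilation.
\end{proof}

Say that $F$ is a \emph{bump of width $T^{-1}$} if it is supported in $[\frac14,2]\cap\{|\rho-1|\lesssim T^{-1}\}$ and $|F^{(k)}|\lesssim T^k$ for all $k$.

\begin{lemma}\label{lem:bump}
Let $\varphi=1$ on $[\frac14,2]$. Suppose that $\|U(t)f\|_{L^p([-T,T]\times X)}\lesssim T^{\delta+1/p}\|f\|_p$ for all $T\geq1$. Then $\|F(\sqrt H)\|_{L^p\to L^p}\lesssim T^\delta$ for every bump $F$ of width $T^{-1}$.
\end{lemma}

\begin{proof}
We have $F(\sqrt H)=\frac1{2\pi}\int\widehat F(t)U(t)\,dt$ and $|\widehat F(t)|\lesssim T^{-1}(1+|t|/T)^{-N}$. Apply H\"older's inequality in $t$ on $|t|\leq T$ and on each region $|t|\sim2^jT$, and sum.
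\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:BR}]
By duality and dilation we may take $p\geq2$ and $\Lambda=1$. For $\rho\geq0$, write
\[
(1-\rho^2)_+^\delta=F_0(\rho)+\sum_{j\geq1}2^{-j\delta}F_j(\rho),
\]
where $F_0\in C_c^\infty(\R)$ is even and $F_j$ is a bump of width $2^{-j}$. Lemma \ref{lem:mult} handles $F_0$. Proposition \ref{prop:main} and Lemma \ref{lem:bump} give $\|F_j(\sqrt H)\|_{p\to p}\lesssim2^{j(\delta(p)+\varepsilon)}$. The series converges when $\delta>\delta(p)$.
\end{proof}

\section{The proof of Theorem \ref{thm:nec}}\label{sec:nec}

We begin with a lower bound on $Y$. For $\mY=0$ it is the sharpness statement of \cite{SSS}. Let $\beta_0\in C_c^\infty(\R)$ be real and equal to $1$ near $0$.

\begin{lemma}\label{lem:lower}
For $2\leq p<\infty$ and large $b$,
\[
\big\|e^{-i\pi\sqrt P}\beta_0(\sqrt P/b)\big\|_{L^p(Y)\to L^p(Y)}\gtrsim b^{(n-2-\mY)a_p}.
\]
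\end{lemma}

\begin{proof}
The kernel is symmetric, so we may work on $L^{p'}$. Take a geodesic of length $\pi$ and multiplicity $\mathsf m=\mY$. Microlocally near its initial covector $\xi_0$, and in suitable coordinates centered at its initial point, $e^{-i\pi\sqrt P}$ has the form
\[
w\mapsto\int e^{i\phi_Y(y,\xi)}a(y,\xi)\widehat w(\xi)\,d\xi
\]
with a symbol $a$ of order $0$; see \cite[Proposition 25.3.3]{Ho}. At the point corresponding to our geodesic, the null space of $\partial_\xi^2\phi_Y$ consists of the vertical vectors that the geodesic flow sends to vertical vectors. It has dimension $\mathsf m+1$, counting the radial direction. So $\partial_\xi^2\phi_Y$ has rank at least $d-1-\mathsf m$ nearby.

Let $w$ be $b^dw_0(by)$, cut off to the coordinate patch. Here $\widehat{w_0}\in C_c^\infty$ is supported in a small ball around a small positive multiple of $\xi_0$. Then $\beta_0(\sqrt P/b)w=w+O(b^{-N})$, and
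\[
\|w\|_2\sim b^{d/2},\qquad\|w\|_{p'}\lesssim b^{\frac d2-da_p}.
\]
Put $w_1=e^{-i\pi\sqrt P}w$. By unitarity $\|w_1\|_2\sim b^{d/2}$. Stationary phase in $d-1-\mathsf m$ variables gives $\|w_1\|_\infty\lesssim b^{(d+\mathsf m+1)/2}$. From $\|w_1\|_2^2\leq\|w_1\|_\infty^{2-p'}\|w_1\|_{p'}^{p'}$ we get $\|w_1\|_{p'}\gtrsim b^{\frac d2-(\mathsf m+1)a_p}$. Dividing by $\|w\|_{p'}$ proves the lemma.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:nec}]
Let $0\leq\chi\in C_c^\infty((1,2))$ be nonzero, and put $\check\chi(s)=\int e^{isr}\chi(r)\,dr$. Choose $0\leq F\in C_c^\infty(\R)$ supported so close to $0$ that $\int F\check\chi\neq0$ and $\int F\check\chi^2\neq0$. For large $T$, put
\[
F_T(\rho)=F(T(\rho-1)),\qquad N(T)=\|F_T(\sqrt H)\|_{L^p(X)\to L^p(X)}.
\]

\textbf{Step 1: Either hypothesis gives $N(T)\lesssim T^\delta$.}
Suppose that \eqref{est:LS} holds. Apply it to $(1+H)^{\delta/2}\varphi(\sqrt H/T)f$ and dilate; negative times follow by complex conjugation. By Lemma \ref{lem:mult}(iii), the hypothesis of Lemma \ref{lem:bump} holds, and that lemma gives the bound.

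Suppose that \eqref{est:BR} holds with $\delta\geq0$. Put $G(\Lambda)=F_T(\sqrt\Lambda)$, and let $G^{(\delta+1)}$ be its Weyl fractional derivative. The classical subordination formula reads
\[
G(H)=c_\delta\int_0^\infty G^{(\delta+1)}(\Lambda)\,\Lambda^\delta(1-H/\Lambda)_+^\delta\,d\Lambda.
\]
The function $G^{(\delta+1)}$ vanishes for $\Lambda\geq2$ and is $O(T^{\delta+1}(1+T|\Lambda-1|)^{-\delta-2})$. Again $N(T)\lesssim T^\delta$.

\textbf{Step 2: The test functions.}
Let $b=T^{\frac12-\varepsilon}$ and
\[
I(\nu,\rho)=\int j_\nu(\rho r)e^{-ir}\chi(r/T)\,dr.
\]
For $\nu\lesssim b$ and $\rho\in\supp F_T$, insert Lemma \ref{lem:bessel}(iii). The terms with $e^{-i(\rho+1)r}$ are $O(T^{-N})$. For $K=K(N,\varepsilon)$ large, we get
\begin{equation}\label{I}
I(\nu,\rho)=\frac{Te^{-\frac{i\pi\nu}2-\frac{i\pi}4}}{\sqrt{2\pi}}\Big(\check\chi(T(\rho-1))+\sum_{k=1}^Kc_k(\rho,T)\frac{Q_k(\nu^2)}{T^k}\Big)+O(T^{-N}),
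\end{equation}
where the $c_k$ are bounded and do not depend on $\nu$.

\textbf{Step 3: The first condition.}
Take $v_0=e^{-ir}\chi(r/T)e_0(y)$. By \eqref{weights}, the corresponding function on $X$ has $L^p$ norm $\sim T^{\frac1p-da_p}$. By \eqref{kernel} and \eqref{I},
\[
F_T(\sqrt H)v_0=e_0(y)\int F_T(\rho)j_{\nu_0}(\rho r)I(\nu_0,\rho)\,d\rho.
\]
As $T\to\infty$, this converges to a nonzero multiple of $j_{\nu_0}(r)e_0(y)$, uniformly on $1\leq r\leq2$. Hence $N(T)\gtrsim T^{da_p-\frac1p}=T^{na_p-\frac12}$, and $\delta\geq na_p-\frac12$.

\textbf{Step 4: The second condition.}
For $w\in L^p(Y)$, define
\[
B_Tw=T^{-1}\int e^{-ir}\chi(r/T)\,\Big[F_T(\sqrt H)\big(e^{-ir}\chi(r/T)\,w\big)\Big](r,\cdot)\,dr.
\]
By H\"older's inequality and \eqref{weights}, $\|B_T\|_{L^p(Y)\to L^p(Y)}\lesssim N(T)$. By \eqref{kernel}, $B_T$ is the function of $\sqrt P$ given by
\[
B_T(\nu)=T^{-1}\int F_T(\rho)I(\nu,\rho)^2d\rho.
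\]
For $\nu\lesssim b$, \eqref{I} shows that
\[
B_T(\nu)=e^{-i\pi\nu}\big(c_*+\Pi_T(\nu^2/T)\big)+O(T^{-N}),\qquad c_*=-\frac i{2\pi}\int F\check\chi^2\neq0.
\]
Here $\Pi_T$ is a polynomial with bounded degree and bounded coefficients, and $\Pi_T(0)=O(T^{-1})$.

Smooth compactly supported functions of $P/b^2$ are bounded on $L^p(Y)$ uniformly in $b$ \cite[Section 2]{BGT}. So, on the range of $\beta_0(\sqrt P/b)$, the operator $\Pi_T(P/T)$ has $L^p$ norm $O(b^2/T)=o(1)$. The error $O(T^{-N})$ also has $L^p$ norm $o(1)$ there, if $N$ is large. Therefore
\[
\frac{|c_*|}2\big\|e^{-i\pi\sqrt P}\beta_0(\sqrt P/b)\big\|_{p\to p}\leq\|B_T\beta_0(\sqrt P/b)\|_{p\to p}+o(1)\lesssim N(T)+o(1).
\]
By Lemma \ref{lem:lower}, $N(T)\gtrsim T^{(\frac12-\varepsilon)(n-2-\mY)a_p}$. Comparing with Step 1 and letting $\varepsilon\to0$, we obtain $\delta\geq\frac{n-2-\mY}2a_p$.
\end{proof}

Corollary \ref{cor:sharp} is the case $\mY=0$ of Theorem \ref{thm:nec}, combined with Theorems \ref{thm:LS} and \ref{thm:BR}.

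\end{document}
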